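\documentclass{IEEEtran}
\usepackage{amsmath,amssymb}
\newtheorem{definition}{Definition}[section]
\newtheorem{assumption}[definition]{Assumption}
\newtheorem{problem}[definition]{Problem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\Ptr}{\Phi^{\mathrm{tr}}}

\begin{document}

\title{Geometric Programming for Polynomial-Time Approximation of Feynman Integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper addresses the question of whether a Feynman integral can be evaluated to a given accuracy in time polynomial in the size of its graph. Previous general algorithms take exponential time. We give a fully polynomial randomized approximation scheme for all convergent scalar Euclidean integrals whose superficial degree of convergence $\omega$ lies between $0$ and half the dimension, with arbitrary masses and momenta. This class contains all Feynman periods. The scheme also covers massive integrals with any $\omega\ge0$, provided that the momenta are small relative to the masses, or that the kinematics are fixed and the graph has logarithmic diameter. The proof adapts the geometric programming approach to positive linear systems. In logarithmic variables, and with the electrical flow of the graph as an auxiliary variable, the problem reduces to estimating the volume of a convex body and sampling from it. We also show that the unrestricted question has a negative answer unless $\mathrm{NP}=\mathrm{RP}$: already in four dimensions, approximating convergent integrals with $n$ edges within a factor of $2^{\sqrt n}$ is NP-hard.
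\end{abstract}

\section{Introduction}

Feynman integrals are the terms of perturbation theory in quantum field theory. Each is attached to a graph and has about as many integration variables as the graph has edges. They enter collider predictions and renormalization group functions, and their values are studied in number theory~\cite{Weinzierl}. The standard numerical tool for them is sector decomposition~\cite{Hepp,BH}. Building on Panzer's Hepp bound~\cite{Panzer}, Borinsky~\cite{Bor20} replaced the explicit list of sectors by tropical sampling and reached 17 loops. This method was extended to Minkowski kinematics in~\cite{BMT} and to loop momenta in~\cite{BF}. More recent advances use positivity constraints~\cite{Stieltjes} and direct parametric integration~\cite{Cesinger}.

None of these methods comes with a polynomial bound on its running time. Tropical sampling, for instance, stores a table of size $2^n$ for a graph with $n$ edges. Borinsky~\cite[Section~1.1]{Bor20} raised the problem of evaluating a graph to a given accuracy in time polynomial in its loop order, and pointed to Markov chains as a possible route. Five years later, he recorded in~\cite{Bor25} that all known algorithms for individual integrals were still exponential. The algorithms in~\cite{Salvatori,Bor25} sample from the sum over all graphs of a given order, in the latter case at polynomial cost per sample. However, they do not evaluate a prescribed graph. To our knowledge, no polynomial-time algorithm was known even for the periods of $\phi^4$ theory.

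We answer this question for convergent scalar Euclidean integrals. Let $D$ be the dimension and $\omega$ the superficial degree of convergence. If $0\le\omega\le D/2$, the answer is positive for all masses and momenta. For larger $\omega$, the running time is polynomial in the input length and in an explicit parameter $\chi$, which equals one at small momenta. For unrestricted instances, the answer is negative unless $\mathrm{NP}=\mathrm{RP}$. Under the same hypothesis, the polynomial dependence on the inverse accuracy cannot be made polylogarithmic.

Our approach comes from the work of Ogura, Kishida, and Lam~\cite{OKL} on positive linear systems. They describe an implicitly defined system norm through auxiliary variables, and obtain constraints that are jointly convex after the logarithmic substitution of geometric programming~\cite{Boyd}. We apply this idea to integration, with the electrical flow of the graph as the auxiliary variable. The convexity of the logarithm of a positive polynomial has been used for related integrals before, in correlation estimates~\cite{SZ,BS} and in saddle point analysis~\cite{MMT}. Polynomial-time integration of log-concave functions is due to~\cite{DFK,AK,LV}, and our tail estimate is a quantitative form of the power counting in~\cite{Hepp,Speer,Schultka}. What is new here is the resulting approximation scheme, the convexity statement for $\omega>D/2$, and the two hardness theorems.

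Our notation is as follows. We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the maximum norm, and $\one$ for the all-ones vector. The indicator vector of a set $\gamma$ is $\one_\gamma$. For a vector $y$, the vector $e^y$ has entries $e^{y_i}$.

Section~\ref{sec:prob} states the problem. Section~\ref{sec:convex} establishes convexity, Section~\ref{sec:alg} gives the algorithm, and Section~\ref{sec:hard} proves the hardness results. Sections~\ref{sec:ex1} and~\ref{sec:ex2} apply the algorithm to standard field theories, and Section~\ref{sec:concl} lists the cases that remain open.

\section{Problem formulation}\label{sec:prob}

Let $G$ be a connected multigraph with edge set $E=\{1,\dots,n\}$, $n\ge2$. For $\gamma\subset E$, let $L(\gamma)$ be the number of independent cycles in $\gamma$, and put $L=L(E)$. Each edge has an index $\nu_e>0$ and a mass $m_e\ge0$. Each vertex has an external momentum $p_v\in\R^d$, and $\sum_vp_v=0$. We write $p(S)=\sum_{v\in S}p_v$. For a dimension $D>0$, set
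\[
\omega=\sum_e\nu_e-\frac{DL}{2}.
\]

The Symanzik polynomials of $G$ are
\begin{align*}
U(t)&=\sum_T\prod_{e\notin T}t_e,\\
F(t)&=\sum_{T_1,T_2}|p(T_1)|^2\prod_{e\notin T_1\cup T_2}t_e+U(t)\sum_em_e^2t_e,
\end{align*}
where $T$ ranges over the spanning trees and $\{T_1,T_2\}$ over the spanning forests with two components. With $V=F/U$, the parametric Feynman integral is
\begin{equation}\label{eq:J}
J=\int_{(0,\infty)^{n-1}}\frac{\prod_et_e^{\nu_e}}{U(t)^{D/2}V(t)^{\omega}}\bigg|_{t_n=1}\prod_{e<n}\frac{dt_e}{t_e}.
\end{equation}

We recall some classical facts~\cite{Weinzierl,BW}. Orient the edges arbitrarily. A \emph{flow} is a family $k=(k_e)_{e\in E}$ in $\R^d$ whose net outflow at each vertex $v$ is $p_v$. The function $V$ is an electrical energy:
\begin{equation}\label{eq:flow}
V(t)=\min_{\text{flows }k}\ \sum_et_e\bigl(m_e^2+|k_e|^2\bigr).
\end{equation}
By the matrix-tree theorem, $U(t)$ is $\prod_et_e$ times the determinant of the reduced Laplacian with conductances $1/t_e$. Hence $U(t)$ and $V(t)$ can be computed exactly in polynomial time for rational data. If $D=d$ and $\omega>0$, the momentum-space integral satisfies
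\begin{equation}\label{eq:I}
I:=\int\prod_e\frac{1}{(m_e^2+|k_e|^2)^{\nu_e}}\prod_{e\notin T}\frac{d^Dk_e}{\pi^{D/2}}=\frac{\Gamma(\omega)\,J}{\prod_e\Gamma(\nu_e)}.
\end{equation}
Here flows are parametrized by their values outside any one spanning tree $T$. Approximating $I$ is therefore equivalent to approximating $J$. If $\omega=0$, then $J$ does not depend on the masses or momenta and is called the \emph{period} of $G$.

\begin{assumption}[Input]\label{asm}
We have $\omega\ge0$, and the masses and momenta are not all zero. The numbers $D/2$ and $\nu_e$ are fractions with a common denominator $q$, and their numerators and $q$ are written in unary. The numbers $m_e^2$ and the entries of $p_v$ are rationals written in binary.
\end{assumption}

Requiring a nonzero mass or momentum does not exclude periods, since one can be added without changing $J$.

\begin{problem}\label{prb}
Given such an input and $\varepsilon,\delta\in(0,1)$, decide whether $J<\infty$. If so, output $\hat J$ such that $|\hat J-J|\le\varepsilon J$ with probability at least $1-\delta$.
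\end{problem}

An algorithm that solves this problem in time polynomial in the input length, $1/\varepsilon$, and $\log(1/\delta)$ is a \emph{fully polynomial randomized approximation scheme} (FPRAS).

To measure the difficulty of an instance, call a vertex \emph{external} if $p_v\ne0$, and let $\ell$ be the number of external vertices. Set
\[
P^2=\frac{\ell}{4}\sum_v|p_v|^2,\qquad m=\min_em_e .
\]
For two external vertices, $P$ is the magnitude of the momentum entering the graph. In general, $p(S)=-p(S^c)$ and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:P}
|p(S)|\le\tfrac12\textstyle\sum_v|p_v|\le P
\end{equation}
for every vertex set $S$.

\begin{definition}\label{def:chi}
Let $s=\max\{0,\omega-D/2\}$ and $\kappa=\max\{1,P^2/m^2\}$, where $\kappa=1$ if $P=0$ and $\kappa=\infty$ if $P>0=m$. Let $\sigma$ be the least value of $\sum_{e\in T}\nu_e$ over the trees $T\subset G$ that contain all external vertices. With the convention $\infty^0=1$, define
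\[
\chi=\min\{\kappa^s,(2\kappa)^\sigma\}.
\]
\end{definition}

In particular, $\chi=1$ whenever $\omega\le D/2$ or $P\le m$.

\section{Convexity in logarithmic variables}\label{sec:convex}

For $y\in\R^n$, define
\[
\Phi(y)=\tfrac D2\log U(e^y)+\omega\log V(e^y)-\nu^\top y .
\]
Since $U$ and $V$ are homogeneous of degrees $L$ and $1$, the function $\Phi$ is invariant under translations along $\one$. Unless a domain is indicated, integrals in $y$ are taken over the hyperplane $y_n=0$, which we identify with $\R^{n-1}$. Thus $J=\int e^{-\Phi}$.

Suppose that $\chi<\infty$. If $s=0$, let $\Phi_0=\Phi$. If $s>0$, then $\kappa<\infty$, and we set $\theta=1/\kappa$ and
\begin{align*}
V_0(t)&=\textstyle\sum_em_e^2t_e,\qquad V_\theta=V_0+\theta(V-V_0),\\
\Phi_0(y)&=\Phi(y)-s\log\frac{V(e^y)}{V_\theta(e^y)} .
\end{align*}
Note that $V_\theta$ is the function $V$ for the momenta $\sqrt\theta\,p_v$. The main result of this section says that $\Phi_0$ is a convex substitute for $\Phi$.

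\begin{theorem}\label{thm:convex}
If $\chi<\infty$, then $\Phi_0$ is convex, $\Phi-\Phi_0$ is nonnegative and bounded, and $\int e^{-\Phi_0}\le\chi J$.
\end{theorem}

The proof uses two lemmas. The first is the basic fact of geometric programming. A \emph{posynomial} is a nonempty finite sum of monomials with positive coefficients.

\begin{lemma}[\cite{Boyd}]\label{lem:posy}
If $f$ is a posynomial, then $y\mapsto\log f(e^y)$ is convex.
\end{lemma}

This applies to $U$ and $F$, although they can have exponentially many terms. It does not apply to their ratio $V$. For $V$, we keep the minimizer in~\eqref{eq:flow} as a variable.

\begin{lemma}\label{lem:flow}
If $P\le m$, then $y\mapsto\log V(e^y)$ is convex.
\end{lemma}

\begin{IEEEproof}
Let $k$ attain the minimum in~\eqref{eq:flow}. There are Lagrange multipliers $x_v\in\R^d$ such that $t_ek_e=x_u-x_v$ for every edge $e=(u,v)$. Fix such an edge with $k_e\ne0$, and put
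\[
w=k_e/|k_e|,\qquad S=\{z: w^\top x_z\ge w^\top x_u\}.
\]
Then $u\in S$ and $v\notin S$. On every edge between $S$ and its complement, the $w$-component of the flow is directed out of $S$. By~\eqref{eq:P},
\[
|k_e|=w^\top k_e\le w^\top p(S)\le P\le m_e .
\]
Hence, for every $t$, the minimum in~\eqref{eq:flow} may be restricted to the convex set of flows with $|k_e|\le m_e$ for all $e$.

The function $(y_e,k_e)\mapsto e^{y_e}(m_e^2+|k_e|^2)$ has Hessian
\[
e^{y_e}\begin{bmatrix}m_e^2+|k_e|^2&2k_e^\top\\2k_e&2I_d\end{bmatrix}.
\]
The Schur complement of the lower right block is $e^{y_e}(m_e^2-|k_e|^2)$. The function is therefore jointly convex on $|k_e|\le m_e$. Partial minimization preserves convexity, so $V(e^y)$ is convex in $y$.

Finally, take $y,y'\in\R^n$, and let $\lambda=\log V(e^y)$ and $\lambda'=\log V(e^{y'})$. By homogeneity, $V(e^{\,\cdot})$ equals $1$ at $y-\lambda\one$ and at $y'-\lambda'\one$. It is thus at most $1$ on the segment between these points. By homogeneity again, this is the convexity inequality for $\log V(e^{\,\cdot})$.
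\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem~\ref{thm:convex}]
Let $\alpha=\omega-s=\min\{\omega,D/2\}$. Omitting the argument $e^y$, we have
\[
\Phi_0=(\tfrac D2-\alpha)\log U+\alpha\log F+s\log V_\theta-\nu^\top y,
\]
where the third term is absent if $s=0$. The three coefficients are nonnegative. Lemma~\ref{lem:posy} applies to the first two terms, and Lemma~\ref{lem:flow} applies to the third because $\theta P^2\le m^2$. Thus $\Phi_0$ is convex.

The other claims are trivial if $s=0$, so let $s>0$. From $\theta V\le V_\theta\le V$ we obtain $0\le\Phi-\Phi_0\le s\log\kappa$. In particular, $\int e^{-\Phi_0}\le\kappa^sJ$.

It remains to prove $\int e^{-\Phi_0}\le(2\kappa)^\sigma J$. Let $\Phi_{\mathrm{vac}}$ be $\Phi$ with $V$ replaced by $V_0$. Since $V\ge V_\theta\ge V_0$, we have $\Phi_0\ge\Phi_{\mathrm{vac}}$. Let $T$ be a tree attaining $\sigma$, and put $a=\log(2\kappa)\one_T$. The flow supported on $T$ satisfies $|k_e|\le P$ by~\eqref{eq:P}, and $m_e^2+P^2\le2\kappa m_e^2$. Hence~\eqref{eq:flow} gives $V(e^{y-a})\le V_0(e^y)$. Since also $U(e^{y-a})\le U(e^y)$, we obtain
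\[
\Phi(y-a)\le\Phi_{\mathrm{vac}}(y)+\nu^\top a\le\Phi_0(y)+\sigma\log(2\kappa).
\]
Because $\Phi$ is invariant along $\one$, the shift by $a$ does not change $\int e^{-\Phi}$. Integrating the last inequality completes the proof.
\end{IEEEproof}

\section{Polynomial-time approximation}\label{sec:alg}

We now turn the convexity of $\Phi_0$ into an algorithm.

\begin{theorem}\label{thm:main}
For inputs with $\chi<\infty$, Problem~\ref{prb} can be solved in time polynomial in the input length, $\chi$, $1/\varepsilon$, and $\log(1/\delta)$. In particular, there is an FPRAS for all inputs that satisfy $\omega\le D/2$ or $P\le m$.
\end{theorem}

We use the theorem of Dyer, Frieze, and Kannan in the following form. A weak membership oracle for a convex body answers membership queries correctly except within a requested distance of the boundary~\cite{GLS}.

\begin{lemma}[\cite{DFK}]\label{lem:DFK}
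Let a convex body $K$ be given by a weak membership oracle and by the radii of two balls centered at the origin, one contained in $K$ and one containing it. For $\eta\in(0,1)$, each of the following tasks can be done in time polynomial in the dimension, the encoding length of the radii, and $1/\eta$.
\begin{enumerate}
\item Estimate $\operatorname{vol}K$ with relative error at most $\eta$, with probability at least $9/10$.
\item Generate a random point that can be coupled with a uniform point of $K$ so that their distance is at most $\eta$ with probability at least $1-\eta$.
\end{enumerate}
\end{lemma}

To apply it, we must confine the integral to a box of polynomial size. Call $\gamma\subset E$ \emph{carrying} if it contains every edge of positive mass and $p(S)=0$ for each connected component $S$ of the spanning subgraph with edge set $\gamma$. The set $E$ is carrying, the empty set is not, and supersets of carrying sets are carrying. Define
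\[
h(\gamma)=\sum_{e\in\gamma}\nu_e-\frac D2L(\gamma)-\begin{cases}\omega,&\gamma\text{ carrying},\\0,&\text{otherwise}.\end{cases}
\]
Then $h(\emptyset)=h(E)=0$, and $qh$ is integer-valued. Given $y\in\R^n$, choose an ordering $y_{\pi_1}\le\dots\le y_{\pi_n}$, put $\gamma_j=\{\pi_1,\dots,\pi_j\}$, and define
\begin{equation}\label{eq:trop}
\Ptr(y)=\sum_{j=1}^{n-1}h(\gamma_j)\,(y_{\pi_{j+1}}-y_{\pi_j}).
\end{equation}
The value does not depend on how ties are broken. The next proposition is the classical power counting theorem, with the explicit constant that we need.

\begin{proposition}\label{prop:tail}
Let $Q$ be a common denominator of the numbers $m_e^2$ and the entries of the $p_v$, and let
\[
C=\frac{Dn}2\log2+\omega\log\max\Bigl\{nQ^2,\ \sum_em_e^2+nP^2\Bigr\}.
\]
Then $|\Phi-\Ptr|\le C$. Moreover, $J<\infty$ if and only if $h(\gamma)>0$ for all $\emptyset\ne\gamma\subsetneq E$. In that case, $\Phi(y)\ge\|y\|/q-C$ whenever $y_n=0$.
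\end{proposition}

\begin{IEEEproof}
Let $t=e^y$. By Kruskal's algorithm, the largest monomial of $U(t)$ is the product of those $t_{\pi_j}$ for which $\pi_j$ closes a cycle in $\gamma_j$. There are at most $2^n$ monomials, so
\begin{equation}\label{eq:U}
0\le\log U(t)-\sum_j\bigl(L(\gamma_j)-L(\gamma_{j-1})\bigr)y_{\pi_j}\le n\log2.
\end{equation}
Let $i$ be the least index for which $\gamma_i$ is carrying, and put $\tau=t_{\pi_i}$. We claim that
\begin{equation}\label{eq:V}
\frac{\tau}{nQ^2}\le V(t)\le\tau\Bigl(\sum_em_e^2+nP^2\Bigr).
\end{equation}
There is a flow supported on a forest in $\gamma_i$, and it satisfies $|k_e|\le P$. All massive edges also lie in $\gamma_i$. Hence~\eqref{eq:flow} gives the upper bound.

For the lower bound, recall that $\gamma_{i-1}$ is not carrying. If it misses a massive edge, that edge is $\pi_i$, and $V(t)\ge\tau/Q$. Otherwise it has a component $S$ with $p(S)\ne0$, and then $|p(S)|\ge1/Q$. Every edge leaving $S$ has $t_e\ge\tau$. For every flow, the sum of $|k_e|$ over these edges is at least $|p(S)|$. The Cauchy--Schwarz inequality gives $V(t)\ge\tau/(nQ^2)$, which proves~\eqref{eq:V}.

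By~\eqref{eq:U} and~\eqref{eq:V}, $\Phi(y)$ is within $C$ of
\[
-\sum_{j=1}^n\bigl(h(\gamma_j)-h(\gamma_{j-1})\bigr)y_{\pi_j},
\]
which equals $\Ptr(y)$ after summation by parts.

On the cone of a fixed ordering, the gaps $y_{\pi_{j+1}}-y_{\pi_j}$ are coordinates that range freely over $[0,\infty)$. The integral of $e^{-\Ptr}$ over the cone is therefore finite exactly when $h(\gamma_j)>0$ for $1\le j<n$. This gives the convergence criterion. If it holds, then $h(\gamma_j)\ge1/q$ for these $j$. For $y_n=0$, we conclude that $\Ptr(y)\ge(y_{\pi_n}-y_{\pi_1})/q\ge\|y\|/q$.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem~\ref{thm:main}]
We may assume that $\varepsilon\le1/4$.

\emph{Step 1: deciding convergence.} The function $\Ptr$ is positively homogeneous and stays within a constant of the convex function $\Phi_0$. Hence $\Ptr(y)=\lim_{\lambda\to\infty}\Phi_0(\lambda y)/\lambda$ is convex, and so it is subadditive. By~\eqref{eq:trop},
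\begin{align*}
\Ptr(-\one_\gamma)&=h(\gamma),\\
\Ptr(-\one_\gamma-\one_{\gamma'})&=h(\gamma\cap\gamma')+h(\gamma\cup\gamma').
\end{align*}
It follows that $h$ is submodular. For each pair of distinct edges, we minimize $h$ over the sets that contain the first and omit the second. This takes polynomial time~\cite{GLS} and decides the criterion in Proposition~\ref{prop:tail}. From now on, let $J<\infty$.

\emph{Step 2: truncation.} The functions $U$, $V$, and $V_\theta$ are homogeneous and nondecreasing in each variable. In logarithmic variables, their logarithms are therefore Lipschitz for $\|\cdot\|$, with constants $L$, $1$, and $1$. Thus $\Phi$ and $\Phi_0$ are Lipschitz with constant
\[
\Lambda=\tfrac D2L+\omega+\textstyle\sum_e\nu_e=2\sum_e\nu_e .
\]
Since $\Phi(0)\le C$, integration over $[-1,1]^{n-1}$ gives $J\ge e^{-C-\Lambda}$.

Let $B=[-R,R]^{n-1}$. By Proposition~\ref{prop:tail},
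\[
\int_{B^c}e^{-\Phi}\le e^{C-R/(2q)}\!\int e^{-\|y\|/(2q)}\le e^{C-R/(2q)}(4qn)^n .
\]
Choose an integer $R$ within a factor of two above
\[
2q\bigl(2C+\Lambda+n\log(4qn)+\log(1/\varepsilon)\bigr).
\]
By Assumption~\ref{asm}, $R$ is polynomial in the input length and $\log(1/\varepsilon)$. Moreover,
\begin{equation}\label{eq:box}
(1-\varepsilon)J\le\int_Be^{-\Phi}\le J .
\end{equation}

For $y\in B$, we can approximate $e^y$ by a rational vector with polynomially many bits and evaluate $U$, $V$, and $V_\theta$ there exactly. By the Lipschitz bounds, $\Phi$ and $\Phi_0$ can thus be evaluated on $B$ in time polynomial in the input length, $R$, and the requested number of bits.

\emph{Step 3: a convex body.} Compute an integer $c$ with $0\le\Phi_0(0)-\Lambda R-c\le2$. On $B$, the function $\psi=\Phi_0-c$ satisfies $0\le\psi\le\Psi$, where $\Psi=2\Lambda R+2$. Let $M=\lceil\Psi^2/\varepsilon\rceil$, so that $M\ge2\Psi$. Define
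\[
K=\bigl\{(y,z)\in B\times\R^M:\ \|z\|+\psi(y)/M\le1\bigr\}.
\]
By Theorem~\ref{thm:convex}, $K$ is convex. It has polynomial dimension and satisfies
\[
B\times[-\tfrac12,\tfrac12]^M\subset K\subset B\times[-1,1]^M .
\]
The function $\|z\|+\psi(y)/M$ is convex and is at most $1/2$ at the origin. Evaluating it to high precision therefore gives a polynomial-time weak membership oracle for $K$.

The section of $K$ above $y$ has volume $2^M(1-\psi(y)/M)^M$. Since $-x-x^2\le\log(1-x)\le-x$ for $0\le x\le1/2$,
\begin{equation}\label{eq:section}
e^{-\varepsilon}e^{-\psi(y)}\le(1-\psi(y)/M)^M\le e^{-\psi(y)} .
\end{equation}

\emph{Step 4: the estimator.} Let $r=e^{\Phi_0-\Phi}$. This function takes values in $(0,1]$ and is $2s$-Lipschitz. Let $\bar r$ be the mean of $r(y)$ for a uniform point $(y,z)$ of $K$. By~\eqref{eq:box} and~\eqref{eq:section},
\begin{equation}\label{eq:est}
e^{-\varepsilon}(1-\varepsilon)J\le 2^{-M}e^{-c}\,\bar r\,\operatorname{vol}K\le J .
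\end{equation}
By~\eqref{eq:section} and Theorem~\ref{thm:convex}, we also have
\[
2^{-M}e^{-c}\operatorname{vol}K\le\int e^{-\Phi_0}\le\chi J .
\]
Consequently $\bar r\ge1/(2\chi)$.

A tree through the external vertices with total index at most $2\sigma$ can be found in polynomial time~\cite{KMB}. From it we compute a number $\chi'$ with $\chi\le\chi'\le2\chi^2$.

Estimate $\operatorname{vol}K$ by Lemma~\ref{lem:DFK} with relative error $\varepsilon$. Estimate $\bar r$ by averaging $r$ over independent points generated by the same lemma with $\eta=\varepsilon/((2s+1)\chi')$. The bias is at most $(2s+1)\eta\le2\varepsilon\bar r$, and we evaluate $r$ with absolute error at most $\eta$. The variance of a random variable in $[0,1]$ is at most its mean. By Chebyshev's inequality, $O(\chi'/\varepsilon^2)$ points therefore give relative error $O(\varepsilon)$ with probability at least $9/10$.

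By~\eqref{eq:est}, we obtain $J$ with relative error $O(\varepsilon)$ and probability at least $4/5$. It remains to divide $\varepsilon$ by an absolute constant and take the median of $O(1+\log(1/\delta))$ independent runs.
\end{IEEEproof}

\section{Hardness of approximation}\label{sec:hard}

This section shows that two features of Theorem~\ref{thm:main} cannot be removed unless $\mathrm{NP}=\mathrm{RP}$. The first is the dependence on a parameter such as $\chi$.

\begin{theorem}\label{thm:hard}
Let $D=d=4$ and $\nu_e=m_e=1$ for all $e$. It is NP-hard to approximate $J$ within a factor of $2^{\sqrt n}$. This holds even if $J$ is known to be finite and the momenta are integer vectors with entries bounded by a polynomial in $n$.
\end{theorem}

We reduce from the Steiner tree problem. The following lemma results from~\cite{BP} and the PCP theorem~\cite{ALMSS}, after subdividing the edges of length two in~\cite{BP}.

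\begin{lemma}\label{lem:steiner}
There is a constant $c>0$ for which the following is NP-hard. Given a connected graph $H$, a set of terminals, and an integer $b\ge1$, distinguish whether the smallest tree containing the terminals has at most $b$ edges or at least $(1+c)b$ edges.
\end{lemma}

\begin{IEEEproof}[Proof of Theorem~\ref{thm:hard}]
Let $H$ have $N$ edges, where we may assume that $N$ is large. Fix an integer $a\ge2$ with $(1+c/2)(a-1)\ge a+3$. Put $A=N^a$ and $\nu=N^2$. Choose one terminal as the root. Give every other terminal the momentum $(A,0,0,0)$, and give the root the opposite of their sum. Obtain $G$ by replacing each edge of $H$ with a path of $\nu$ edges. Then $n=N^3$, $L\le N$, $\omega>0$, and
\[
I=\int\prod_{e\in H}(1+|k_e|^2)^{-\nu}\prod_{e\notin T}\frac{d^4k_e}{\pi^2},
\]
where $T$ is a spanning tree of $H$ and the integral is over flows on $H$. If $\nu$ is replaced by $3$, this integral is at most $1$. To see this, drop the factors from $T$ and use $\int(1+|k|^2)^{-3}d^4k/\pi^2=1/2$. In particular, $I<\infty$.

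Suppose that every tree containing the terminals has at least $(1+c)b$ edges. For any flow, the edges with $|k_e|\ge A/N$ connect all terminals to the root. Otherwise, some component $S$ of these edges would contain a terminal but not the root. We would have $|p(S)|\ge A$, while the edges leaving $S$ carry less than $A$ in total. Hence at least $(1+c)b$ edges satisfy $|k_e|\ge A/N$. For large $N$, we obtain
\begin{equation}\label{eq:no}
I\le(A/N)^{-2(\nu-3)(1+c)b}\le N^{-2\nu b(a+3)} .
\end{equation}

Suppose instead that a tree $T_0$ with at most $b$ edges contains the terminals. Choose $T\supset T_0$, and integrate only over the region where $|k_e|\le N^{-3}$ for $e\notin T$. This region has measure at least $(N^{-12}/2)^N$. On it, each $k_e$ is within $N^{-2}=1/\nu$ of the flow supported on $T_0$. The edges outside $T_0$ thus contribute at least $(1+\nu^{-2})^{-\nu N}\ge e^{-1}$. On $T_0$ we have $|k_e|\le NA+1$, and hence $1+|k_e|^2\le(2NA)^2\le N^{2(a+2)}$. Therefore
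\begin{equation}\label{eq:yes}
I\ge N^{-14N}N^{-2\nu b(a+2)} .
\end{equation}

The ratio of the bounds in~\eqref{eq:yes} and~\eqref{eq:no} is at least $N^{2N^2-14N}$. For large $N$, this exceeds $(2^{\sqrt n})^2$. By~\eqref{eq:I}, an approximation of $J$ within $2^{\sqrt n}$ distinguishes the two cases of Lemma~\ref{lem:steiner}.
\end{IEEEproof}

The second feature is the polynomial dependence on $1/\varepsilon$.

\begin{theorem}\label{thm:digits}
Let $D=d=1$, let $\nu_e=1$ and $p_v=0$ throughout, and let the masses be positive integers, so that $\chi=1$. Computing $J$ with relative error $2^{-b}$, for $b$ given in unary, is NP-hard under Turing reductions.
\end{theorem}

\begin{IEEEproof}
For a simple graph $H$ on $N$ vertices, let $\operatorname{cut}(S)$ be the number of its edges leaving $S$. It is NP-hard~\cite{BBPP} to compute
\[
\rho=\min_{0<|S|<N}\frac{\operatorname{cut}(S)}{|S|(N-|S|)}.
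\]
Let $G$ be the complete graph on the same vertices. For an integer $a\ge1$, give the edge $uv$ mass $a+1$ if it belongs to $H$, and mass $a$ otherwise.

The function $1/(m_e^2+k^2)$ is the Fourier transform of $e^{-m_e|x|}/(2m_e)$. Hence $I=(2\sqrt\pi)^LW(a)/\prod_e(2m_e)$, where
\[
W(a)=\int_{x_N=0}\exp\Bigl(-\sum_{u<v}m_{uv}|x_u-x_v|\Bigr)dx .
\]
Split this integral according to the order of the $x_v$, and integrate over the gaps between consecutive points. This gives
\[
W(a)=\sum_{\text{orderings}}\ \prod_{j=1}^{N-1}\frac1{aj(N-j)+\operatorname{cut}(S_j)},
\]
where $S_j$ consists of the first $j$ vertices of the ordering.

Let $Z(a)=\prod_{j=1}^{N-1}\prod_{i=0}^{N^2}(aj(N-j)+i)$. Then $ZW$ is a polynomial in $a$ with integer coefficients and degree less than $N^3$. Its values at $a=1,\dots,N^3$ are integers with polynomially many bits. They can therefore be recovered from approximations of $J$ with $b$ polynomial in $N$. Interpolation then determines the rational function $W$.

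For real $a>-\rho$, all terms of $W(a)$ are positive and finite. At least one of them tends to infinity as $a\downarrow-\rho$. Thus $-\rho$ is the largest real pole of $W$, and we find it by testing the roots of $Z$.
\end{IEEEproof}

\section{Example: periods and renormalizable theories}\label{sec:ex1}

Consider a graph with unit indices and $x$ external legs. In $\phi^4$ theory with $D=4$, counting half-edges gives $L=n/2-x/4+1$, and so $\omega=x/2-2$. In $\phi^3$ theory with $D=6$, the same count gives $\omega=x-3$. In both cases, $\omega$ is independent of the loop order, and Theorem~\ref{thm:main} yields the following.

\begin{corollary}
There is an FPRAS for each of the following classes of convergent integrals, at all loop orders and with arbitrary masses and Euclidean momenta:
\begin{enumerate}
\item all Feynman periods, in any dimension;
\item all $\phi^4$ graphs in $D=4$ with four to eight legs;
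\item all $\phi^3$ graphs in $D=6$ with three to six legs.
\end{enumerate}
\end{corollary}

The proof of Theorem~\ref{thm:main} also applies with $\Ptr$ in place of both $\Phi$ and $\Phi_0$. For $\omega=0$, it therefore gives an FPRAS for the Hepp bound $\int e^{-\Ptr}$ of~\cite{Panzer}.

\section{Example: massive theories}\label{sec:ex2}

Now fix a positive mass and the external momenta, and let the graph vary, with unit indices. Then $\kappa$ and $\ell$ are bounded, and the definition of $\chi$ gives three polynomial cases.

\begin{corollary}
In this setting, there is an FPRAS for each family of convergent graphs that satisfies one of the following conditions:
\begin{enumerate}
\item $P\le m$;
\item $\omega=O(\log n)$;
\item the external vertices are within distance $O(\log n)$ of each other.
\end{enumerate}
\end{corollary}

\begin{IEEEproof}
In the first case, $\chi=1$. In the second, $\chi\le\kappa^\omega=n^{O(1)}$. In the third, shortest paths from one external vertex to the others show that $\sigma=O(\log n)$, and so $\chi\le(2\kappa)^\sigma=n^{O(1)}$.
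\end{IEEEproof}

The second case covers massive renormalizable theories with any fixed number of legs. The first and third also apply to super-renormalizable theories, such as $\phi^3$ in $D=3$, where $\omega$ grows linearly with the loop order. The third condition holds for every graph of logarithmic diameter, and hence for almost all regular graphs of any fixed degree at least three~\cite{BV}.

\section{Conclusions and discussion}\label{sec:concl}

We have shown that convergent scalar Euclidean Feynman integrals admit an FPRAS when $0\le\omega\le D/2$, and more generally when $\chi$ is polynomially bounded. Unless $\mathrm{NP}=\mathrm{RP}$, there is no such scheme for all of them, and no scheme whose cost is polynomial in the number of correct digits.

Some cases lie between these results. We do not know whether there is an FPRAS for massless graphs with bounded $\omega>D/2$, or for all massive graphs at fixed $P>m$. We have not treated Minkowski kinematics, the renormalization of divergent graphs, or the sum over all graphs considered in~\cite{Bor25}. Finally, the polynomial in Theorem~\ref{thm:main} has a large degree, and we have not implemented the algorithm. A practical version would apply a log-concave integrator such as that of~\cite{LV} directly to $e^{-\Phi_0}$.

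\begin{thebibliography}{99}
\bibitem{Weinzierl} S.~Weinzierl, \emph{Feynman Integrals}. Springer, 2022.
\bibitem{Hepp} K.~Hepp, ``Proof of the Bogoliubov--Parasiuk theorem on renormalization,'' \emph{Commun. Math. Phys.}, vol.~2, 1966.
\bibitem{BH} T.~Binoth and G.~Heinrich, ``An automatized algorithm to compute infrared divergent multi-loop integrals,'' \emph{Nucl. Phys. B}, vol.~585, 2000.
\bibitem{Panzer} E.~Panzer, ``Hepp's bound for Feynman graphs and matroids,'' \emph{Ann. Inst. H. Poincar\'e D}, vol.~10, 2023.
\bibitem{Bor20} M.~Borinsky, ``Tropical Monte Carlo quadrature for Feynman integrals,'' arXiv:2008.12310, 2020.
\bibitem{BMT} M.~Borinsky, H.~J. Munch, and F.~Tellander, ``Tropical Feynman integration in the Minkowski regime,'' arXiv:2302.08955, 2023.
\bibitem{BF} M.~Borinsky and M.~Fraaije, ``Tropical sampling from Feynman measures,'' arXiv:2504.09613, 2025.
\bibitem{Stieltjes} H.~Brochet \emph{et al.}, ``The Stieltjes bootstrap for Feynman integrals,'' arXiv:2609.37536, 2026.
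\bibitem{Cesinger} L.~Cesinger, A.~Kardos, M.~Klann, S.-O. Moch, and O.~Schnetz, ``Pushing Feynman integrals to higher loops via direct parametric integration,'' arXiv:2611.39615, 2026.
\bibitem{Bor25} M.~Borinsky, ``Tropicalized quantum field theory and global tropical sampling,'' arXiv:2508.14263, 2025.
\bibitem{Salvatori} G.~Salvatori, ``All loop scattering as a sampling problem,'' arXiv:2503.07707, 2025.
\bibitem{OKL} M.~Ogura, M.~Kishida, and J.~Lam, ``Geometric programming for optimal positive linear systems,'' arXiv:1904.12976, 2019.
\bibitem{Boyd} S.~Boyd, S.-J. Kim, L.~Vandenberghe, and A.~Hassibi, ``A tutorial on geometric programming,'' \emph{Optim. Eng.}, vol.~8, 2007.
\bibitem{SZ} T.~Spencer and M.~R. Zirnbauer, ``Spontaneous symmetry breaking of a hyperbolic sigma model in three dimensions,'' \emph{Commun. Math. Phys.}, vol.~252, 2004.
\bibitem{BS} D.~Brydges and T.~Spencer, ``Fluctuation estimates for sub-quadratic gradient field actions,'' \emph{J. Math. Phys.}, vol.~53, 2012.
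\bibitem{MMT} S.-J. Matsubara-Heo, S.~Mizera, and S.~Telen, ``Four lectures on Euler integrals,'' \emph{SciPost Phys. Lect. Notes}, no.~75, 2023.
\bibitem{DFK} M.~Dyer, A.~Frieze, and R.~Kannan, ``A random polynomial-time algorithm for approximating the volume of convex bodies,'' \emph{J. ACM}, vol.~38, 1991.
\bibitem{AK} D.~Applegate and R.~Kannan, ``Sampling and integration of near log-concave functions,'' in \emph{Proc. STOC}, 1991.
\bibitem{LV} L.~Lov\'asz and S.~Vempala, ``Fast algorithms for logconcave functions: sampling, rounding, integration and optimization,'' in \emph{Proc. FOCS}, 2006.
\bibitem{Speer} E.~R. Speer, ``Ultraviolet and infrared singularity structure of generic Feynman amplitudes,'' \emph{Ann. Inst. H. Poincar\'e A}, vol.~23, 1975.
\bibitem{Schultka} K.~Schultka, ``Toric geometry and regularization of Feynman integrals,'' arXiv:1806.01086, 2018.
\bibitem{BW} C.~Bogner and S.~Weinzierl, ``Feynman graph polynomials,'' \emph{Int. J. Mod. Phys. A}, vol.~25, 2010.
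\bibitem{GLS} M.~Gr\"otschel, L.~Lov\'asz, and A.~Schrijver, \emph{Geometric Algorithms and Combinatorial Optimization}. Springer, 1988.
\bibitem{KMB} L.~Kou, G.~Markowsky, and L.~Berman, ``A fast algorithm for Steiner trees,'' \emph{Acta Inform.}, vol.~15, 1981.
\bibitem{BP} M.~Bern and P.~Plassmann, ``The Steiner problem with edge lengths 1 and 2,'' \emph{Inform. Process. Lett.}, vol.~32, 1989.
\bibitem{ALMSS} S.~Arora, C.~Lund, R.~Motwani, M.~Sudan, and M.~Szegedy, ``Proof verification and the hardness of approximation problems,'' \emph{J. ACM}, vol.~45, 1998.
\bibitem{BBPP} P.~Bonsma, H.~Broersma, V.~Patel, and A.~Pyatkin, ``The complexity of finding uniform sparsest cuts in various graph classes,'' \emph{J. Discrete Algorithms}, vol.~14, 2012.
\bibitem{BV} B.~Bollob\'as and W.~Fernandez de la Vega, ``The diameter of random regular graphs,'' \emph{Combinatorica}, vol.~2, 1982.
\end{thebibliography}

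\end{document}
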